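\documentclass[12pt]{article}

\usepackage{latexsym,amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Tor}{\mathcal I}

\newtheorem{lem}{Lemma}
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\newenvironment{proof}{\noindent\textbf{Proof.}}{\hspace*{\fill}$\Box$\par\medskip}

\begin{document}
\title{Mapping class groups are not linear in subexponential dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma$ be an orientable surface of finite type and genus $g\geq 3$.
We show that over any field a faithful linear representation of
$\Mod(\Sigma)$ has dimension at least $2^{g-3}$. Such representations were
known not to exist in positive characteristic, but in characteristic zero
the best lower bound was quadratic in $g$. We also show that, when $\Sigma$
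has at most one puncture or boundary component, every irreducible
representation of dimension less than $2^{g-6}$ factors through $Sp(2g,\Z)$.
\end{abstract}

\section{Introduction}

A group is linear if it embeds in $GL(d,\F)$ for some dimension $d$ and some
field $\F$. Braid groups are linear \cite{big}, \cite{kra}, and so is the
mapping class group of the closed surface of genus 2 \cite{bbud},
\cite{kork}, while $Aut(F_n)$ is not linear for $n\geq 3$ \cite{fp}. For the
mapping class group $\Mod(\Sigma)$ of a surface of genus $g\geq 3$ the
question is open, and progress has come from restricting either $\F$ or $d$.

As regards the field, Button \cite{but} ruled out positive characteristic,
using a result of Bridson \cite{bri} on centralisers of Dehn twists. The
argument extends to all representations without unipotent elements of
infinite order \cite{but2}, but it does not apply to a general
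representation in characteristic zero. As regards the dimension, Franks and
Handel \cite{fh} and Korkmaz \cite{kork2} showed that complex
representations of dimension less than $2g$ are trivial, and Korkmaz showed
that a faithful one has $d\geq 3g-2$. Kaufmann, Salter, Zhang and Zhong
\cite{kszz} classified the representations with $d\leq 3g-3$ when $g\geq4$
and there is at most one puncture or boundary component. Brevidelli raised
the bound for faithful representations to $4g-3$ for $g\geq 7$ \cite{bre1},
and very recently to $g(g-1)+1$ \cite{bre2}.

Here we obtain an exponential bound, valid over every field. Combined with
Button's theorem it reads as follows (Corollary \ref{faithful}).
\begin{quote}
{\it Let $\Sigma$ be an orientable surface of finite type and genus
$g\geq 3$. If $\Mod(\Sigma)$ embeds in $GL(d,\F)$ then $\F$ has
characteristic zero and $d\geq 2^{g-3}$. If $\Sigma$ is not closed then
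$d\geq 2^{g-2}$.}
\end{quote}
This exceeds $g(g-1)+1$ from genus 10 onwards, and from genus 8 onwards if
$\Sigma$ is not closed. In a slightly smaller range we can say much more
(Theorem \ref{torelli} and Corollary \ref{irred}).
\begin{quote}
{\it If $\Sigma$ has at most one puncture or boundary component and
$d<2^{g-6}$, then the Torelli group acts unipotently in every
$d$-dimensional representation of $\Mod(\Sigma)$ over any field.}
\end{quote}
Thus there is no family of irreducible representations whose dimensions grow
polynomially in $g$ and which do not factor through $Sp(2g,\Z)$. This
answers Question 1.2 of \cite{kszz}, which is also discussed in \cite{bre2}.

From \cite{fh} and \cite{kork2} we take the idea of letting a subsurface act
on subspaces defined by Dehn twists outside it, and then using that its
mapping class group is perfect. Brevidelli \cite{bre1}, \cite{bre2} studies
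representations in which $(T_x-1)(T_y-1)=0$ for disjoint nonseparating
curves $x,y$, and we use the analogous relation with any number of factors.
A nonzero product of $m$ factors forces dimension at least $2^m$. A longest
nonzero product then gives a vector which depends linearly, in a suitable
sense, on each of $m$ disjoint curves. The disc pushing subgroup has
generators which each cross at most one of these curves, and this allows us
to show that it fixes such a vector when $m$ is minimal.

We do not decide whether $\Mod(\Sigma)$ is linear in characteristic zero,
nor whether the closed genus 2 group is linear in positive characteristic.

\section{Proof}

All modules are finite dimensional over a field $\F$. A group acts
{\it unipotently} if its image is conjugate to a group of upper
unitriangular matrices, in which case the image is nilpotent. This property
is unaffected by extending the field, so in proofs we take $\F$ to be
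algebraically closed. The exponential comes from the following fact of
linear algebra.

\begin{prop} \label{double}
Let $s_i,t_i\in GL(d,\F)$ satisfy $s_it_is_i=t_is_it_i$ for $1\leq i\leq m$,
and suppose that $s_i,t_i$ commute with $s_j,t_j$ whenever $i\neq j$. If
$(s_1-t_1)\cdots(s_m-t_m)\neq 0$ then $d\geq 2^m$.
\end{prop}
\begin{proof}
Let $A_i$ be the algebra generated by $s_i$ and $t_i$, and let $J_i$ be the
two sided ideal of $A_i$ generated by its elements of square zero. We claim
that $s_i-t_i\in J_i$.

As $A_i$ is finite dimensional, every idempotent of $A_i/J_i$ lifts to an
idempotent $\epsilon$ of $A_i$. For $u\in A_i$ both $\epsilon u(1-\epsilon)$
and $(1-\epsilon)u\epsilon$ have square zero, so all idempotents of
$A_i/J_i$ are central. Hence $A_i/J_i$ is a product of local algebras with
residue field $\F$, and its group of units is nilpotent. The images of $s_i$
and $t_i$ therefore generate a nilpotent group, whose abelianisation is
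cyclic by the braid relation. Such a group is cyclic, and the braid relation
then makes the two images equal. This proves the claim.

Since the $A_i$ commute with one another, there are $z_i\in A_i$ with
$z_i^2=0$ and a vector $u$ with $z_1\cdots z_mu\neq 0$. The $2^m$ vectors
$(\prod_{i\in K}z_i)u$, for $K\subseteq\{1,\ldots,m\}$, are linearly
independent. Indeed, given a nontrivial relation, take a minimal $K$ with
nonzero coefficient and apply $\prod_{i\notin K}z_i$ to get
$z_1\cdots z_mu=0$.
\end{proof}

Now let $R$ be a compact connected oriented surface of genus $r$. Mapping
classes fix the boundary pointwise, curves are simple and closed, and $T_x$
is the Dehn twist about $x$. If $Y$ is a subsurface of $R$, or is obtained
by cutting $R$, we also write $\Mod(Y)$ for its image in $\Mod(R)$. A
{\it cut system} is an ordered family of disjoint curves with connected
complement. We use the following standard facts (see \cite{fm},
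\cite{kork3}).

\begin{itemize}
\item[(a)] $\Mod(R)$ is transitive on cut systems of each size. If $a$ and
$b$ meet once then $T_aT_bT_a=T_bT_aT_b$ and $T_aT_b(a)=b$.

\item[(b)] If $r\geq 2$ then $\Mod(R)$ is generated by twists about
nonseparating curves. If $a$ and $b$ meet once, it is also generated by
$T_a$ and the mapping class group of $R$ cut along $b$.

\item[(c)] If $r\geq 3$, the curves $a,b$ meet once, and $T_a,T_b$ act in
the same way on a module, then $\Mod(R)$ acts trivially on it. For any two
nonseparating curves are joined by a sequence of curves in which neighbours
meet once, so the image is cyclic, whereas $\Mod(R)$ is perfect.

\item[(d)] Suppose that $r\geq 2$ and that $\widehat R$ is obtained by
capping a boundary component $\partial$ with a disc. The kernel $\pi$ of the
surjection $\Mod(R)\to\Mod(\widehat R)$ is the {\it disc pushing subgroup}.
It is a central extension of $\pi_1(\widehat R)$ by
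$\langle T_\partial\rangle$, and conjugation induces the natural action of
$\Mod(R)$ on $\pi_1(\widehat R)$. A simple loop lifts to $T_xT_{x'}^{-1}$,
where $x,x'$ bound an annular neighbourhood of the loop containing the disc.
\end{itemize}

\begin{lem} \label{gen}
Let $r\geq 2$, let $b,b'$ be nonseparating curves which together with
$\partial$ bound a pair of pants, and let $a$ meet each of $b,b'$ once. Then
$\Mod(R)$ is generated by $T_a$ and the twists about curves disjoint from
$b\cup b'$.
\end{lem}
\begin{proof}
Let $H$ be the subgroup that these twists generate and let $R_0$ be the
complement of the pair of pants. In $\widehat R$ the pair of pants becomes
an annulus, so $R_0$ is $\widehat R$ cut along $b$, and $H$ maps onto
$\Mod(\widehat R)$ by (b). As $T_\partial\in H$, it is enough to show that
the image $\Lambda$ of $H\cap\pi$ in $\pi_1(\widehat R)$ is the whole group.
Note that $\Lambda$ is invariant under $H$ and contains the core $\beta$ of
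the annulus.

If a curve $y$ crosses a simple loop $\gamma$ once, then $T_y(\gamma)$ is
the product of $\gamma$ with $\hat y^{\pm1}$, where $\hat y$ follows
$\gamma$ as far as $y$, goes round $y$ and returns. Taking $\gamma=\beta$
and $y=a$ shows that $\Lambda$ contains the simple loop $\alpha$ parallel to
$a$. Taking $\gamma=\alpha$ then shows that $\hat y\in\Lambda$ for every
curve $y\subset R_0$ which crosses the arc $\alpha\cap R_0$ once. These
curves include $b$ and its band sums with simple loops in $R_0$ cut along
that arc, so the loops $\hat y$ generate $\pi_1(R_0)$. Together with
$\alpha$ they generate $\pi_1(\widehat R)$.
\end{proof}

Fix disjoint one holed tori $h_1,\ldots,h_r$ in $R$, called {\it handles},
and curves $a_i,b_i\subset h_i$ meeting once. On any module put
\[N_x=T_x-1,\qquad \Delta_i=T_{a_i}-T_{b_i},\qquad e_i=-N_{a_i}N_{b_i}.\]
The {\it degree} of a nonzero module $M$ is the largest $m\geq0$ with
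$\Delta_1\cdots\Delta_mM\neq 0$. By Proposition \ref{double} it is at most
$\log_2\dim M$.

For $I\subseteq\{1,\ldots,r\}$ let $G_I$ be the mapping class group of $R$
cut along the $a_i$ with $i\in I$. It contains these $T_{a_i}$. We call a
nonzero vector $v$ {\it $I$-linear} if it is fixed by $G_I$ and $e_iv=v$ for
all $i\in I$. The model is the tensor $\bigotimes_{i\in I}[a_i]$ in a tensor
power of the homology of $R$.

\begin{prop} \label{exist}
Let $M$ be a $\Mod(R)$-module of degree $m\leq r-3$.
\begin{itemize}
\item[(i)] $N_{x_1}\cdots N_{x_{m+1}}M=0$ for every cut system
$(x_1,\ldots,x_{m+1})$.
\item[(ii)] The subspace $e_1\cdots e_mM$ is nonzero, and its nonzero
vectors are $\{1,\ldots,m\}$-linear.
\end{itemize}
\end{prop}
\begin{proof}
(i) We show by induction on $j$ that
$N_{a_1}\cdots N_{a_j}\Delta_{j+1}\cdots\Delta_{m+1}M=0$, which holds for
$j=0$. Given this for some $j\leq m$, put
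\[X=N_{a_1}\cdots N_{a_j}\Delta_{j+2}\cdots\Delta_{m+1}\]
and let $Y$ be the complement of the $m$ handles which appear in $X$. Then
$Y$ has genus $r-m\geq 3$, and $\Mod(Y)$ commutes with $X$ and so acts on
$XM$. There $T_{a_{j+1}}$ and $T_{b_{j+1}}$ agree, so the action is trivial
by (c) and $N_{a_{j+1}}XM=0$. The case $j=m+1$ gives (i), by (a).

(ii) Let $I=\{1,\ldots,m\}$. By (i) and (b), the group $G_I$ fixes
$N_{a_1}\cdots N_{a_m}M$ pointwise, and this subspace contains
$e_1\cdots e_mM$. Since $T_{a_i}\in G_I$, we also get from (a) that
\begin{equation} \label{square}
N_{x_i}N_{x_1}\cdots N_{x_m}M=0
\end{equation}
for every cut system $(x_1,\ldots,x_m)$ and every $i\leq m$.

Fix $i\in I$ and let $X=\prod_{j\in I\setminus\{i\}}X_j$, where each $X_j$
is either $\Delta_j=N_{a_j}-N_{b_j}$ or $e_j$. The subspace $XM$ is
invariant under $x=N_{a_i}$ and $y=N_{b_i}$. Moreover $X$ is a sum of terms
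each having a left factor $\prod_{j\neq i}N_{x_j}$ with
$x_j\in\{a_j,b_j\}$, so (\ref{square}) gives $x^2=y^2=0$ on $XM$. On this
subspace the braid relation therefore becomes $x+xyx=y+yxy$. Multiplying on
the left by $x$ gives the first of the following identities, and rearranging
gives the second:
\[e_i^2=e_i,\qquad \Delta_i=e_ix-ye_i\qquad\mbox{on }XM.\]
By the second, $\Delta_iXM\neq0$ implies $e_iXM\neq 0$. Starting from
$\Delta_1\cdots\Delta_mM\neq 0$ and replacing one factor at a time, we
obtain $e_1\cdots e_mM\neq0$. By the first, each $e_i$ is the identity on
this subspace.
\end{proof}

The next step is the main one. From now on $\partial$ is a boundary
component of $R$, with disc pushing subgroup $\pi$.

\begin{prop} \label{push}
Let $v\in M$ be $I$-linear with $|I|\leq r-3$, and suppose that $M$ has no
$J$-linear vector with $|J|<|I|$. Then $\pi$ fixes $v$.
\end{prop}
\begin{proof}
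Join $\partial$ to each handle and to each other boundary component by
disjoint arcs in the complement of the handles. These give the usual simple
generators of $\pi_1(\widehat R)$: one for each $a_i$, each $b_i$ and each
other boundary component. By (d), $\pi$ is generated by $T_\partial$ and the
corresponding elements $T_xT_{x'}^{-1}$. All of these lie in $G_I$, and so
fix $v$, except for those coming from $b_i$ with $i\in I$.

So take $i\in I$ and write $a=a_i$, $b=b_i$. The generator in question is
$T_bT_{b'}^{-1}$, where $b$, $b'$ and $\partial$ bound a pair of pants which
misses the other handles, and $b'$ meets $a$ once. We must show that
\[w=(T_b-T_{b'})v=N_bv-N_{b'}v\]
is zero. Put $J=I\setminus\{i\}$ and let $R'$ be $R$ cut along the $a_j$
with $j\in J$.

We have $N_av=0$ and $N_aN_bv=-v$, so
\[T_aT_bv=v+N_av+N_bv+N_aN_bv=N_bv.\]
Now $v$ is fixed by the twist about every curve of $R'$ disjoint from $a$,
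and $T_aT_b$ takes $a$ to $b$. Hence $N_bv$ is fixed by the twist about
every curve of $R'$ disjoint from $b$.

On cutting $R'$ along $a$, both $b$ and $b'$ become simple arcs joining the
two copies of $a$. By change of coordinates there is $\psi\in G_I$ with
$\psi(b)=b'$. As $\psi$ fixes $v$ and commutes with $T_a$, we have
$N_{b'}v=\psi N_bv$ and $N_aN_{b'}v=-v$. In particular $N_{b'}v$ is fixed by
the twist about every curve of $R'$ disjoint from $b'$.

Thus $w$ is fixed by the twists about curves of $R'$ disjoint from
$b\cup b'$. It is also fixed by $T_a$, because $N_aw=-v+v=0$. By Lemma
\ref{gen} applied to $R'$, it is fixed by $G_J$. Finally $T_b$ and $T_{b'}$
commute with $e_j$ for $j\in J$, so $e_jw=w$. If $w$ were nonzero it would
be $J$-linear, contrary to hypothesis.
\end{proof}

\begin{thm} \label{unip}
Let $R$ be a compact orientable surface of genus $r$ with nonempty boundary.
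In any representation of $\Mod(R)$ of dimension less than $2^{r-2}$, over
any field, the disc pushing subgroup of each boundary component acts
unipotently.
\end{thm}
\begin{proof}
Let $M$ be a composition factor. It has degree at most $r-3$ by Proposition
\ref{double}, so by Proposition \ref{exist} it contains an $I$-linear vector
with $|I|\leq r-3$. Choose one with $|I|$ least. By Proposition \ref{push}
it is fixed by $\pi$. As $\pi$ is normal, its fixed vectors form a
submodule, which must be all of $M$.
\end{proof}

Write $\Sigma_g$ for the closed surface of genus $g$ and $\Sigma_g^1$ for
the surface with one boundary component.

\begin{co} \label{faithful}
Let $\Sigma$ be an orientable surface of finite type and genus $g\geq 3$,
and suppose that $\Mod(\Sigma)$ embeds in $GL(d,\F)$. Then $\F$ has
characteristic zero and $d\geq 2^{g-3}$. If $\Sigma$ is not closed then
$d\geq 2^{g-2}$.
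\end{co}
\begin{proof}
The statement about the characteristic is \cite[Corollary 4]{but}. If
$\Sigma$ is not closed, take a subsurface $R\cong\Sigma_g^1$. Cap the
boundary components of $\Sigma$ with punctured discs and then forget all but
one puncture. This maps the image of $\pi$ in $\Mod(\Sigma)$ onto the point
pushing subgroup $\pi_1(\Sigma_g)$, so that image is not nilpotent. Theorem
\ref{unip} now gives $d\geq 2^{g-2}$. If $\Sigma$ is closed then
$\Mod(\Sigma_{g-1}^1)$ embeds in $\Mod(\Sigma)$ \cite[Theorem 3.18]{fm}. Its
disc pushing subgroup maps onto $\pi_1(\Sigma_{g-1})$, and in the same way
$d\geq 2^{g-3}$.
\end{proof}

The threshold in Theorem \ref{unip} cannot be made superexponential. Let
$\Gamma=\pi_1(\Sigma_g)$. Then $\Mod(\Sigma_g^1)$ acts through $Aut(\Gamma)$
on $\bigoplus_\chi H^1(\Gamma;\C_\chi)$, where $\chi$ runs over the
nontrivial homomorphisms $\Gamma\to\{\pm1\}$. This space has dimension
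$(4^g-1)(2g-2)$, and pushing along $\gamma$ acts on each summand by the
scalar $\chi(\gamma)$.

\medskip

We turn to the Torelli group $\Tor(\Sigma_g^1)$, the kernel of
$\Mod(\Sigma_g^1)\to Sp(2g,\Z)$. Build $\Sigma_g^1$ by attaching the handles
$h_1,\ldots,h_g$, in this order, along disjoint arcs in the boundary of a
disc. For $J\subseteq\{1,\ldots,g\}$ let $S_J$ be the union of the disc and
the handles $h_j$ with $j\in J$, and write $[k,l]=\{k,\ldots,l\}$. The
groups $\Mod(S_{[1,t]})$ and $\Mod(S_{[t+1,g]})$ commute, and $\Mod(S_J)$
commutes with twists in $h_j$ for $j\notin J$. We need three known results.

\begin{prop} \label{known}
Let $g\geq 3$.
\begin{itemize}
\item[(i)] {\rm(\cite[Theorem 1]{john2})} $\Mod(\Sigma_g^1)$ is generated by
the Lickorish twists, and hence by the subgroups $\Mod(S_{\{i,i+1\}})$.
\item[(ii)] {\rm(\cite{john1})} $\Tor(\Sigma_g^1)$ is generated by the
elements $T_xT_{x'}^{-1}$ where $x,x'$ are nonseparating curves which
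together bound a two holed torus.
\item[(iii)] {\rm(\cite[Proposition 4.5]{cp}, building on \cite{put})}
$\Tor(\Sigma_g^1)$ is generated by the subgroups $\Tor(S_J)$ with $|J|=3$.
\end{itemize}
\end{prop}

\begin{lem} \label{sub}
Let $\rho$ be a representation of $\Mod(\Sigma_g)$ of dimension less than
$2^{g-3}$, and let $S\subset\Sigma_g$ be the complement of a handle. Then
$\Tor(S)$ acts unipotently.
\end{lem}
\begin{proof}
Note that $g\geq4$. Let $a,b$ be curves in the handle which meet once. Let
$R$ be $\Sigma_g$ cut along $a$ and let $\pi$ be the disc pushing subgroup
of one of its boundary components. Capping this component gives $S$ with a
collar, so $\Mod(R)=\pi\cdot\Mod(S)$. By Theorem \ref{unip} the group
$P=\rho(\pi)$ is nilpotent.

The group $\Tor(S)$ acts on $P$ by conjugation and centralises
$Z=\langle\rho(T_a)\rangle$. As $P/Z$ is a quotient of $\pi_1(S)$, it acts
trivially on the abelianisation of $P/Z$, and so on every factor of the
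lower central series of $P/Z$. It thus stabilises a finite normal series of
$P$. The stabiliser of such a series in $Aut(P)$ is nilpotent, by a theorem
of Kaloujnine (see \cite{hall}). So the image $E$ under $\rho$ of some term
of the lower central series of $\Tor(S)$ centralises $P$.

Now $E$ is normalised by $\rho(\Mod(S))$ and centralised by $P$ and
$\rho(T_b)$, so by (b) it is normal in the image of $\rho$. It is
centralised by $\rho(T_a)$, hence by all the conjugates of this element, and
these generate the image. Thus $E$ is central and $\rho(\Tor(S))$ is
nilpotent.

Each generator $T_xT_{x'}^{-1}$ of $\Tor(S)$ given by Proposition
\ref{known}(ii) lies in the disc pushing subgroup of the complement of a
handle, namely a handle lying between $x$ and $x'$. So it is unipotent by
Theorem \ref{unip}. The unipotent elements of a nilpotent linear group form
a subgroup \cite[Chapter 7]{weh}, and the lemma follows by Kolchin's
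theorem.
\end{proof}

\begin{thm} \label{torelli}
In any representation of $\Mod(\Sigma_g^1)$ of dimension less than
$2^{g-6}$, over any field, $\Tor(\Sigma_g^1)$ acts unipotently.
\end{thm}
\begin{proof}
Passing to composition factors, it is enough to show that $\Tor(\Sigma_g^1)$
fixes a nonzero vector in an irreducible module $V$ of dimension less than
$2^{g-6}$. By Theorem \ref{unip} the action factors through
$\Mod(\Sigma_g)$, so by Lemma \ref{sub} the group $T=\Tor(S_{[1,g-1]})$ acts
unipotently. Put $V_0=V$ and let $V_{k+1}$ be spanned by the vectors
$(f-1)u$ with $f\in T$ and $u\in V_k$. Each $V_k$ is invariant under
$\Mod(S_{[1,g-1]})$, and $V_k=0$ for large $k$.

Call a nonzero vector $v$ {\it special} if, for some $m\leq g-7$, it is
fixed by $\Mod(S_{[m+1,g]})$ and $e_iv=v$ for all $i\leq m$. As $V$ has
degree at most $g-7$, special vectors exist by Proposition \ref{exist}. Let
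$k$ be greatest such that $V_k$ contains a special vector $v$, and let $m$
be as in the definition. We show that $\Tor(\Sigma_g^1)$ fixes $v$.

If not, Proposition \ref{known}(iii) gives $f\in\Tor(S_J)$ with $|J|=3$ and
$fv\neq v$. By change of coordinates, some element of $\Mod(S_{[m+1,g]})$
takes $S_J$ to $S_{J'}$ with $J'\subseteq[1,m+3]$. This element fixes $v$,
so after conjugating $f$ we may assume that $J\subseteq[1,m+3]$. Then
\[y=(f-1)v\]
is a nonzero vector of $V_{k+1}$. It is fixed by $\Mod(S_{[m+4,g]})$ and
satisfies $e_iy=y$ for all $i\in[1,m]\setminus J$.

For $m+3\leq t\leq g$ let $M_t$ be the $\Mod(S_{[1,t]})$-module generated by
$y$, and let $m_t$ be its degree. The $m_t$ are nondecreasing, and are at
most $g-7$ by Proposition \ref{double}. Also $m_{m+3}\geq m-3$. For
otherwise Proposition \ref{exist}(i) would show that the product of the
$e_i$ with $i\in[1,m]\setminus J$ kills $M_{m+3}$, whereas it fixes $y$.
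Thus $t-m_t$ is at most 6 when $t=m+3$, is at least 7 when $t=g$, and
increases by at most one at each step. So there is some $t\leq g-1$ with
\[m_t=m_{t+1}=t-6.\]

Put $m'=t-6\leq g-7$. By Proposition \ref{exist}(ii) applied to $M_t$, there
is a nonzero $v'\in e_1\cdots e_{m'}M_t$. By the same result applied to
$M_{t+1}$, it is fixed by $\Mod(S_{[m'+1,t+1]})$ and satisfies $e_iv'=v'$
for $i\leq m'$. It is also fixed by $\Mod(S_{[t+1,g]})$, because this group
fixes $y$ and commutes with $\Mod(S_{[1,t]})$. These two groups generate
$\Mod(S_{[m'+1,g]})$ by Proposition \ref{known}(i), so $v'$ is special. But
$t\leq g-1$ gives $v'\in M_t\subseteq V_{k+1}$, contradicting the choice of
$k$.
\end{proof}

\begin{co} \label{irred}
Let $\Sigma$ be an orientable surface of finite type and genus $g$ with at
most one puncture or boundary component. Over any field, the Torelli group
acts unipotently in every representation of $\Mod(\Sigma)$ of dimension less
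than $2^{g-6}$. In particular every irreducible representation in this range
factors through $Sp(2g,\Z)$.
\end{co}
\begin{proof}
Capping maps $\Mod(\Sigma_g^1)$ onto $\Mod(\Sigma)$ and $\Tor(\Sigma_g^1)$
onto the Torelli group of $\Sigma$, so Theorem \ref{torelli} applies. A
normal subgroup which acts unipotently on an irreducible module acts
trivially.
\end{proof}

\begin{thebibliography}{99}

\bibitem{big} S.\,J.\,Bigelow,
{\it Braid groups are linear},
J. Amer. Math. Soc. {\bf 14} (2001) 471--486.

\bibitem{bbud} S.\,J.\,Bigelow and R.\,D.\,Budney,
{\it The mapping class group of a genus two surface is linear},
Algebr. Geom. Topol. {\bf 1} (2001) 699--708.

\bibitem{bre1} T.\,Brevidelli,
{\it Lower bounds for faithful linear representations of subgroups of the
mapping class group}, \texttt{arXiv:2510.12591}.

\bibitem{bre2} T.\,Brevidelli,
{\it On the kernels of mapping class group representations of dimension at
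most $g(g-1)$}, \texttt{arXiv:2612.01997}.

\bibitem{bri} M.\,R.\,Bridson,
{\it Semisimple actions of mapping class groups on CAT(0) spaces},
Geometry of Riemann surfaces, 1--14, London Math. Soc. Lecture Note Ser.
368, Cambridge Univ. Press, 2010.

\bibitem{but} J.\,O.\,Button,
{\it Mapping class groups are not linear in positive characteristic},
\texttt{arXiv:1610.08464}.

\bibitem{but2} J.\,O.\,Button,
{\it Aspects of non positive curvature for linear groups with no infinite
order unipotents}, \texttt{arXiv:1811.00898}.

\bibitem{cp} T.\,Church and A.\,Putman,
{\it Generating the Johnson filtration},
Geom. Topol. {\bf 19} (2015) 2217--2255.

\bibitem{fm} B.\,Farb and D.\,Margalit,
{\it A primer on mapping class groups},
Princeton Mathematical Series 49, Princeton Univ. Press, 2012.

\bibitem{fp} E.\,Formanek and C.\,Procesi,
{\it The automorphism group of a free group is not linear},
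J. Algebra {\bf 149} (1992) 494--499.

\bibitem{fh} J.\,Franks and M.\,Handel,
{\it Triviality of some representations of $MCG(S_g)$ in $GL(n,\C)$,
$\mathit{Diff}(S^2)$ and $\mathit{Homeo}(\mathbb T^2)$},
Proc. Amer. Math. Soc. {\bf 141} (2013) 2951--2962.

\bibitem{hall} P.\,Hall,
{\it Some sufficient conditions for a group to be nilpotent},
Illinois J. Math. {\bf 2} (1958) 787--801.

\bibitem{john1} D.\,Johnson,
{\it Homeomorphisms of a surface which act trivially on homology},
Proc. Amer. Math. Soc. {\bf 75} (1979) 119--125.

\bibitem{john2} D.\,Johnson,
{\it The structure of the Torelli group I: A finite set of generators for
$\mathcal I$}, Ann. of Math. {\bf 118} (1983) 423--442.

\bibitem{kszz} J.\,Kaufmann, N.\,Salter, Z.\,Zhang and X.\,Zhong,
{\it Linear representations of the mapping class group of dimension at most
$3g-3$}, \texttt{arXiv:2507.11365}.

\bibitem{kork} M.\,Korkmaz,
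{\it On the linearity of certain mapping class groups},
Turkish J. Math. {\bf 24} (2000) 367--371.

\bibitem{kork3} M.\,Korkmaz,
{\it Low-dimensional homology groups of mapping class groups: a survey},
Turkish J. Math. {\bf 26} (2002) 101--114.

\bibitem{kork2} M.\,Korkmaz,
{\it Low-dimensional linear representations of mapping class groups},
J. Topol. {\bf 16} (2023) 899--935.

\bibitem{kra} D.\,Krammer,
{\it Braid groups are linear},
Ann. of Math. {\bf 155} (2002) 131--156.

\bibitem{put} A.\,Putman,
{\it Small generating sets for the Torelli group},
Geom. Topol. {\bf 16} (2012) 111--125.

\bibitem{weh} B.\,A.\,F.\,Wehrfritz,
{\it Infinite linear groups},
Ergebnisse der Mathematik und ihrer Grenzgebiete 76, Springer, 1973.

\end{thebibliography}
\end{document}
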